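\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\haus}{\operatorname{haus}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}
\title[Nearest neighbors in Wasserstein space]{Nearest neighbors in Wasserstein space with doubly logarithmic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a nearest neighbor data structure for the quadratic Wasserstein distance, and for $W_p$ with any fixed $p\geq 1$, between $m$-point clouds in Euclidean space of arbitrary dimension. Its approximation factor is $O(\log\log m)$, its size is nearly linear in the number of clouds, and its query time is an arbitrarily small power of that number. This solves the nearest neighbor problem raised by Andoni, Naor and Neiman, with a factor far below their lower bound for embeddings into $\ell_1$. The construction represents each measure by a polytope of couplings with a common baseline, and rests on a search theorem for polytopes. We also obtain the factor $O(\log\log N)$ for arbitrary measures on an arbitrary $N$-point metric space.
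\end{abstract}

\maketitle

\noindent{\footnotesize\textbf{MSC 2020 subject classification}: 68P05, 49Q22, 68W25, 51F30}

\section*{Introduction}

In the approximate nearest neighbor problem, one preprocesses $n$ objects so that an object almost closest to a given query can be found without inspecting all of them. When the objects are point clouds or histograms, they are naturally compared by the cost of transporting one onto the other. For the Earth Mover's Distance $W_1$, Charikar \cite{Cha} and Indyk and Thaper \cite{IT} obtained a logarithmic approximation factor by embedding into $\ell_1$. For clouds of $m$ points in high dimension, the work of Andoni, Indyk and Krauthgamer \cite{AIK} and of Chen, Jayaram, Levi and Waingarten \cite{CJLW} gave factors polylogarithmic in $m$ and in the dimension. Jayaram, Waingarten and Zhang \cite{JWZ} then reached $\log m\,(\log\log m)^{O(1)}$ with data-dependent hashing.

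These methods use the fact that $W_1$ is induced by a norm, which fails for $p>1$. Andoni, Naor and Neiman \cite{ANN16} pointed out that no nontrivial nearest neighbor algorithm was known for the quadratic distance $W_2$, even over $\R^3$. They also identified an obstacle: sketches of constant size, and in particular embeddings into $\ell_1$, lose a factor of order at least the square root of the logarithm of the size of the instance (see also \cite{ANN18}). Passing through $W_1$ is possible, but it costs a factor $m^{1-1/p}$.

We show that the approximation factor $O(\log\log m)$ can be achieved for every fixed $p$, with space $n^{1+\eta}$ and query time $n^{\eta}$, up to factors polynomial in the description of one cloud. Here $\eta>0$ is arbitrary. The approximation factor depends neither on $n$ nor on the dimension. To get around the obstacle, we do not assign a single vector to a measure. We assign to it a polytope of vectors, and the choice of a vector in this polytope is made anew at every node of a search tree, in a way which depends on the data stored at that node.

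Several ingredients have precedents. Describing measures by their couplings with a common baseline is the principle behind generalized quantiles \cite{EGH} and linearized optimal transport \cite{Wang,MDC}. Maps defined only on a ball were used for nearest neighbor search by Bartal and Gottlieb \cite{BG} and by Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANNRW}. Their repeated use to shrink the radius, combined with the sparse covers of Awerbuch and Peleg \cite{AP}, comes from work on $\ell_p$ by Krauthgamer, Petruschka and Sapir \cite{KPS,KP}. Our tree duplicates data along doubly exponential thresholds, as does Indyk's structure for $\ell_\infty$ \cite{Indyk}. The contribution of this paper is the representation of $W_p$ by polytopes, together with the selection rule which makes such thresholds usable for them.

Section 1 introduces convex lifts and compares their distances with $W_p$. Section 2, which does not involve transportation, solves the search problem for polytopes. Section 3 combines the two and contains the main results, Theorems \ref{thm:finite} and \ref{thm:clouds}. Two standard tools are recalled in the appendix.

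\subsection*{Notations and conventions}

All probability measures have finite support in a metric space $(X,\mathsf d)$. For a cost $c\geq0$, we write $T_c(\sigma,\mu)$ for the minimum of $\int c\,d\pi$ over the couplings $\pi$ of $\sigma$ and $\mu$. It is a convex function of $\sigma$. The distance $W_p$ is $(T_{\mathsf d^p})^{1/p}$. The exponent $p\geq1$ is a fixed rational number, and $\eta$ is the reciprocal of an integer. Logarithms are in base two.

We denote by $|\cdot|$ the Euclidean norm and by $\|\cdot\|$ the $\ell_1$ norm. For nonempty compact sets $K,K'\subset\R^M$, $\dist(K,K')$ is the least $\ell_1$ distance between a point of $K$ and a point of $K'$, and $\haus(K,K')$ is their Hausdorff distance in $\ell_1$. A \emph{polytope of size $s$} is a bounded affine image of the solution set of a system of linear inequalities, the whole description being rational and $s$ bits long. Minimizing a sum of positive parts of affine functions over such a set is a linear program. We fix a deterministic polynomial time solver, and ``the minimizer'' always refers to its output.

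A \emph{$D$-approximate nearest neighbor structure} for distinct measures $\nu_1,\dots,\nu_n$ is a randomized data structure which, for each fixed query $q$, returns with probability at least $2/3$ a measure $\nu_i$ such that $W_p(q,\nu_i)\leq D\min_jW_p(q,\nu_j)$. Bounds on size and time hold in expectation. Implicit constants, and the polynomials denoted by $\poly$, may depend on $p$ and $\eta$, and in Section 2 on the parameter $\delta$.

\section{Convex lifts: a local description of Wasserstein space}

\subsection{Motivation: the instability of optimal couplings}

Fix a baseline measure $\rho$. The optimal coupling of $\rho$ and $\mu$ determines $\mu$, and it is tempting to use it as a coordinate. But it is not continuous in $\mu$. If $\rho$ is uniform on the points $(\pm1,0)$ and $\mu_t$ is uniform on the points $\pm(t,1)$, the optimal coupling jumps as $t$ crosses $0$.

Continuity is restored if we keep all the couplings of moderate cost whose second marginal is close to $\mu$. They form a convex set, and this set has a point which satisfies the closeness constraint with room to spare. A small violation of that constraint can then be repaired by a small step towards this point.

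\subsection{Lifts over a baseline}

Let $\alpha\in(0,1/2]$ and $\varepsilon\in(0,1/6]$ be rational.

\begin{definition}[Frame]
A \emph{frame} of radius $R>0$ consists of a baseline $\rho=\sum_i\rho_i\delta_{x_i}$ and of a finite set $Y_i\subset X$ for each $i$. A measure $\mu$ is \emph{resolved} by the frame if there is an array $\pi_{iy}\geq0$, $y\in X$, such that
\[
\sum_y\pi_{iy}=\rho_i,\qquad \sum_{i,y}\pi_{iy}\delta_y=\mu,\qquad \sum_{i,y}\pi_{iy}\,\mathsf d(x_i,y)^p\leq R^p,
\]
and such that, whenever $\pi_{iy}>0$, some $y'\in Y_i$ satisfies $\mathsf d(y,y')\leq\alpha\,(R+\mathsf d(x_i,y))$.
\end{definition}

In order to work with rational data, we fix a rational cost $c$ and two rational numbers $B$ and $\tau$ with
\[
(\mathsf d/R)^p\leq c\leq(1+\varepsilon)(\mathsf d/R)^p,\qquad B=2^{\lceil p\rceil+1},\qquad 4(2\alpha)^p\leq\tau\leq8(2\alpha)^p .
\]

\begin{definition}[Convex lift]
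Let $\Pi(\mu)$ be the set of arrays $\pi_{iy}\geq0$, $y\in Y_i$, such that
\[
\sum_y\pi_{iy}=\rho_i,\qquad\sum_{i,y}\pi_{iy}\,c(x_i,y)\leq B,\qquad T_c(\bar\pi,\mu)\leq\tau,
\]
where $\bar\pi=\sum_{i,y}\pi_{iy}\delta_y$. Let $F(\pi)$ be the probability vector whose coordinates are the numbers $\pi_{iy}\,c(x_i,y)/B$, followed by one coordinate which brings the total to $1$. The \emph{lift} of $\mu$ is $K(\mu)=F(\Pi(\mu))$.
\end{definition}

The map $F$ is affine, and the constraint on $T_c$ becomes linear once a coupling of $\bar\pi$ and $\mu$ is added to the variables. Thus $K(\mu)$ is a polytope in dimension $1+\sum_i|Y_i|$, of size polynomial in the descriptions of the frame and of $\mu$.

\begin{proposition}\label{prop:lift}
Lifts have the following properties.
\begin{enumerate}
\item[(i)] If $\mu$ is resolved, then $K(\mu)$ is nonempty.
\item[(ii)] If $\mu$ and $\nu$ are resolved and $W_p(\mu,\nu)\leq\varepsilon\alpha R/p$, then $\haus(K(\mu),K(\nu))\leq12\varepsilon$.
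\item[(iii)] If $K(\mu)$ and $K(\nu)$ are nonempty and $\dist(K(\mu),K(\nu))\leq\alpha^p$, then $W_p(\mu,\nu)\leq40\alpha R$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling the metric we have $R=1$.

(i) In the array which shows that $\mu$ is resolved, move each mass from $(i,y)$ to $(i,y')$, and call the result $\pi^\mu$. Minkowski's inequality gives $W_p(\bar\pi^\mu,\mu)\leq2\alpha$ and $\sum\pi^\mu_{iy}\mathsf d(x_i,y)^p\leq(1+2\alpha)^p\leq2^p$. Since $c\leq2\mathsf d^p$, it follows that
\begin{equation}\label{eq:slater}
\pi^\mu\in\Pi(\mu)\qquad\text{and}\qquad T_c(\bar\pi^\mu,\mu)\leq\tau/2 .
\end{equation}

(ii) Let $\pi\in\Pi(\mu)$. We have $W_p(\bar\pi,\mu)\leq\tau^{1/p}$ and $\tau^{1/p}\geq2\alpha$, so that $W_p(\bar\pi,\nu)\leq\tau^{1/p}(1+\varepsilon/(2p))$. Therefore
\[
T_c(\bar\pi,\nu)\leq(1+\varepsilon)e^{\varepsilon/2}\tau\leq(1+3\varepsilon)\tau .
\]
Put $\pi'=(1-6\varepsilon)\pi+6\varepsilon\pi^\nu$. By convexity and (\ref{eq:slater}),
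\[
T_c(\bar\pi',\nu)\leq(1-6\varepsilon)(1+3\varepsilon)\tau+3\varepsilon\tau\leq\tau .
\]
The other constraints are linear and hold for both $\pi$ and $\pi^\nu$. Hence $\pi'\in\Pi(\nu)$, and $\|F(\pi')-F(\pi)\|\leq12\varepsilon$. The roles of $\mu$ and $\nu$ can be exchanged.

(iii) Take $\pi\in\Pi(\mu)$ and $\pi'\in\Pi(\nu)$ with $\|F(\pi)-F(\pi')\|\leq\alpha^p$. We compare $\bar\pi$ and $\bar\pi'$ by the usual weighted total variation argument \cite[Theorem 6.15]{Villani}. For each $i$, leave the mass $\min(\pi_{iy},\pi'_{iy})$ at $y$, and couple the two remainders, which have the same total mass, in any way. Since $\mathsf d(y,y')^p\leq2^{p-1}(\mathsf d(x_i,y)^p+\mathsf d(x_i,y')^p)$, we get
\[
W_p(\bar\pi,\bar\pi')^p\leq2^{p-1}\sum_{i,y}|\pi_{iy}-\pi'_{iy}|\,c(x_i,y)\leq2^{p-1}B\alpha^p\leq(8\alpha)^p .
\]
As $\tau^{1/p}\leq16\alpha$, the triangle inequality yields $W_p(\mu,\nu)\leq16\alpha+8\alpha+16\alpha$.
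\end{proof}

\section{Searching among polytopes}

By Proposition \ref{prop:lift}, it is enough to solve the following problem: knowing that a query polytope is very close to some data polytope in Hausdorff distance, find a data polytope which nearly meets it. In this section all polytopes are nonempty subsets of
\[
\Sigma(M,H)=\Big\{f\in\R^M:\ 0\leq f_e\leq H/M,\ \sum_ef_e=1\Big\},\qquad 4\leq H\leq M .
\]
We put $\ell=\lceil\log\log H\rceil$, and we fix a rational $\delta\in(0,1)$.

\subsection{The overflow functional}

Let $\gamma=\eta\delta/18$ and $\kappa=8/\gamma$. For a positive integer $A$, to be chosen shortly, define
\[
u_0=A\ell,\qquad u_{j+1}=\lceil(1+\eta)u_j\rceil,\qquad t_j=2^{u_j},
\]
so that
\begin{equation}\label{eq:growth}
2t_j\leq t_{j+1}\leq2t_j^{1+\eta}.
\end{equation}
Let $J$ be the least index with $t_J\geq H$. Since $(1+\eta)^{1/\eta}\geq2$, we have $J\leq\ell/\eta$. The set $\mathcal T$ of \emph{thresholds} consists of two families:
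\begin{itemize}
\item the \emph{fine} thresholds $\gamma(1+\gamma)^k$, $k=0,1,\dots$, up to and including the first one which is at least $2t_0$;
\item the \emph{coarse} thresholds $t_j/2$ and $t_j$, for $0\leq j<J$.
\end{itemize}
Its cardinality $L$ is at most $C(\eta,\delta)A\ell$. We can therefore fix $A$, depending only on $\eta$ and $\delta$, in such a way that for every $\ell\geq1$,
\begin{equation}\label{eq:choice}
t_0^{\eta/4}\geq2L\qquad\text{and}\qquad t_0^{\eta/2}\geq16\kappa/\eta .
\end{equation}
From now on $L=O(\ell)$.

\begin{definition}[Overflow; Selection]
A \emph{reference} is a vector $w\in\R^M$ with $w_e\geq1/M$ for all $e$ and $\sum_ew_e\leq2$. The \emph{overflow} of $f$ is
\[
\Phi_w(f)=\sum_{t\in\mathcal T}\sum_e\,(f_e-tw_e)_+ .
\]
The \emph{selection} of a polytope $K$ is the minimizer of $\Phi_w$ over $K$.
\end{definition}

The functional $\Phi_w$ is convex and $L$-Lipschitz for the $\ell_1$ norm, and $0\leq\Phi_w\leq L$ on $\Sigma(M,H)$. Our first lemma says that, between the selections of two close polytopes, little mass can cross a threshold.

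\begin{lemma}\label{lem:cross}
Let $f$ and $g$ be the selections of $K$ and $K'$, and suppose that $\haus(K,K')\leq\theta$. Then
\begin{equation}\label{eq:cross}
\sum_e\ \sum_{t\in\mathcal T:\ g_e<tw_e<f_e}(f_e-tw_e)\leq2L\theta .
\end{equation}
\end{lemma}

\begin{proof}
Some point of $K$ is within $\theta$ of $g$, so $\Phi_w(f)\leq\Phi_w(g)+L\theta$. Let $\Phi_w'(g;v)$ be the one-sided derivative of $\Phi_w$ at $g$ in the direction $v$. It is a sum over the pairs $(t,e)$ of terms equal to $v_e$, $0$ or $(v_e)_+$, and so it is $L$-Lipschitz in $v$. Take $f'\in K'$ within $\theta$ of $f$. Since $g$ minimizes $\Phi_w$ over the convex set $K'$, we have $\Phi_w'(g;f'-g)\geq0$, whence $\Phi_w'(g;f-g)\geq-L\theta$. It follows that
\[
\Phi_w(f)-\Phi_w(g)-\Phi_w'(g;f-g)\leq2L\theta .
\]
By convexity, the contribution of each pair $(t,e)$ to the left-hand side is nonnegative. It equals $f_e-tw_e$ when $g_e<tw_e<f_e$.
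\end{proof}

For $f\in\Sigma(M,H)$ and $0\leq j<J$, let
\[
E_j(f)=\{e:\ 2t_jw_e\leq f_e<2t_{j+1}w_e\}.
\]
We call the elements of these sets the \emph{heavy} coordinates of $f$. Since $f_e\leq Hw_e$, every other coordinate satisfies $f_e<2t_0w_e$.

\begin{lemma}\label{lem:dicho}
In the setting of Lemma \ref{lem:cross}, suppose that $\theta\leq\gamma/(8L)$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $\|f-g\|\leq\eta\delta/2$;
\item[(b)] the set $G$ of pairs $(e,j)$ with $e\in E_j(f)$ and $g_e\geq t_jw_e$ satisfies $\sum_{(e,j)\in G}f_e\geq\gamma/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right-hand side of (\ref{eq:cross}) is at most $\gamma/4$.

Suppose first that the heavy coordinates carry a mass greater than $\gamma$ under $f$. If $e\in E_j(f)$ and $g_e<t_jw_e$, the threshold $t_j$ contributes at least $f_e/2$ to (\ref{eq:cross}). Such coordinates therefore carry a mass at most $\gamma/2$, and (b) holds.

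Suppose now that the heavy coordinates carry a mass at most $\gamma$. Let $e$ be a coordinate which is not heavy and has $f_e>g_e$, and let $t$ be the least fine threshold with $tw_e>g_e$. It exists because $g_e<2t_0w_e$, and it satisfies $tw_e\leq g_e+\gamma g_e+\gamma w_e$. Thus
\[
f_e-g_e\leq(f_e-tw_e)_++\gamma g_e+\gamma w_e ,
\]
and the first term on the right, if it is not zero, appears in (\ref{eq:cross}). Summing over $e$ and adding the heavy coordinates, we find
\[
\sum_e(f_e-g_e)_+\leq\gamma/4+\gamma+2\gamma+\gamma .
\]
Since $f$ and $g$ have the same total mass, $\|f-g\|\leq9\gamma=\eta\delta/2$.
\end{proof}

\subsection{Adapting the reference to the data}

Alternative (b) is useful only if few data polytopes share a heavy coordinate. This can be arranged through the choice of $w$. Let $(K_i)_{i\in S}$ be a finite family of polytopes of size at most $s$, let $f^i$ be their selections for a reference $w$, and put
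\[
S(e,j)=\{i\in S:\ f^i_e\geq t_jw_e\},\qquad0\leq j<J .
\]

\begin{lemma}\label{lem:ref}
In time $|S|\poly(M,s)$ one can compute a reference $w$, whose coordinates are powers of two divided by $M$, such that
\begin{equation}\label{eq:rare}
|S(e,j)|\leq\frac{2L}{t_j}\,|S|\qquad\text{for all $e$ and $j$.}
\end{equation}
\end{lemma}

\begin{proof}
Start from $w_e=1/M$. As long as some pair $(e,j)$ violates (\ref{eq:rare}), double $w_e$ and recompute the selections. To analyze this procedure, consider
\[
\Psi(w)=\frac1{|S|}\sum_{i\in S}\ \min_{K_i}\Phi_w\ \in[0,L].
\]
Doubling $w_e$ increases no overflow. For $i\in S(e,j)$, it lowers the term of $\Phi_w(f^i)$ indexed by $(t_j/2,e)$ by $t_jw_e/2$, where $w_e$ is the value before doubling. Hence $\Psi$ drops by at least $Lw_e$, while the total mass of $w$ grows by $w_e$. The total mass can thus grow by at most $1$ altogether, and $w$ remains a reference. Each step adds at least $1/M$, so there are at most $M$ steps.
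\end{proof}

\subsection{The search tree}

We can now solve the search problem.

\begin{theorem}\label{thm:poly}
There is a rational $c_0=c_0(\eta,\delta)\in(0,1]$ with the following property. Given polytopes $K_1,\dots,K_n\subset\Sigma(M,H)$ of size at most $s$, one can build a randomized data structure in time and space $n^{1+3\eta}\poly(M,s,\log n)$. On a query polytope $K\subset\Sigma(M,H)$ of size at most $s$, it runs in time $n^{2\eta}\poly(M,s,\log n)$, and it returns either nothing or an index $i$ with $\dist(K,K_i)\leq\delta$. If some index $i^*$ satisfies $\haus(K,K_{i^*})\leq c_0/\ell$, it returns an index with probability at least $1/2$.
\end{theorem}

\begin{proof}
Choose $c_0$ so that $c_0/\ell\leq\gamma/(8L)$ for all $\ell$.

\smallskip\noindent\textbf{Construction.}
Each node of the tree carries a nonempty set $S$ of indices, and the root carries all of them. The node stores the reference $w$ given by Lemma \ref{lem:ref}, the selections $(f^i)_{i\in S}$, and the $\ell_1$ structure of Proposition \ref{prop:lsh} for these vectors. For each pair $(e,j)$ such that $S(e,j)$ is nonempty, independently with probability
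\[
\lambda_{e,j}=\min(1,\kappa t_{j+1}w_e),
\]
we create a child carrying $S(e,j)$ and build it recursively with fresh randomness. By (\ref{eq:choice}) and (\ref{eq:rare}), a child has at most half as many indices as its parent, so the tree is finite.

\smallskip\noindent\textbf{Query.}
At a node, compute the selection $f$ of $K$ for the reference of the node, and submit $f$ to the $\ell_1$ structure. If it finds an index $i$ with $\|f-f^i\|\leq\delta$, return $i$. Otherwise, search recursively all the existing children $(e,j)$ with $e\in E_j(f)$. Any index returned satisfies $\dist(K,K_i)\leq\delta$.

\smallskip\noindent\textbf{Success.}
We show by induction on $|S|$ that a search started at a node with $i^*\in S$ returns an index with probability at least $1/2$. The vectors $w$, $f$ and $f^{i^*}$ are determined by $S$ and $K$. Apply Lemma \ref{lem:dicho} with $g=f^{i^*}$. In case (a), the $\ell_1$ structure succeeds with probability at least $1/2$.

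In case (b), every set $S(e,j)$ with $(e,j)\in G$ contains $i^*$. By induction and independence, the probability of failure is at most $\prod_G(1-\lambda_{e,j}/2)$. If one of these $\lambda_{e,j}$ equals $1$, we are done. If not, $\lambda_{e,j}=\kappa t_{j+1}w_e\geq\kappa f_e/2$ on $G$, so that $\sum_G\lambda_{e,j}\geq\kappa\gamma/4=2$, and the product is at most $\exp(-1)<1/2$.

\smallskip\noindent\textbf{Space.}
By (\ref{eq:choice}), $(2L)^{1+3\eta}\leq t_j^\eta$. Using (\ref{eq:rare}), $\sum_ew_e\leq2$ and (\ref{eq:growth}), the expected sum of $(|S'|/|S|)^{1+3\eta}$ over the children $S'$ of a node is at most
\[
\sum_j2\kappa t_{j+1}\Big(\frac{2L}{t_j}\Big)^{1+3\eta}\leq4\kappa\sum_jt_j^{-\eta}\leq\frac{8\kappa}{\eta}\,t_0^{-\eta}\leq\frac12 .
\]
Summing over generations, the expected sum of $|S|^{1+3\eta}$ over all nodes is at most $2n^{1+3\eta}$. A node takes time and space $|S|^{1+\eta}\poly(M,s,\log n)$.

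\smallskip\noindent\textbf{Time.}
For $e\in E_j(f)$, (\ref{eq:growth}) gives $\lambda_{e,j}\leq\kappa t_j^\eta f_e$. Also $(2L)^{2\eta}\leq t_j^{\eta/2}$. The expected sum of $(|S'|/|S|)^{2\eta}$ over the children to be searched is therefore at most
\[
\sum_j\sum_{e\in E_j(f)}\kappa t_j^\eta f_e\Big(\frac{2L}{t_j}\Big)^{2\eta}\leq\kappa t_0^{-\eta/2}\leq\frac12 .
\]
Hence the expected sum of $|S|^{2\eta}$ over the visited nodes is at most $2n^{2\eta}$. A visit takes time $|S|^\eta\poly(M,s,\log n)$.
\end{proof}

\section{Nearest neighbors under $W_p$}

\subsection{Shrinking the radius}

Lifts describe only a ball around their baseline. We first show that this is sufficient. Consider a class of measures in which every nonzero $W_p$ distance lies in $[2^{-\beta},2^{\beta-1}]$, for an integer $\beta\geq1$. Let $P$ bound the description length of a measure and the time needed to compute a rational estimate $\widehat W$ with $W_p\leq\widehat W\leq2W_p$.

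\begin{definition}[Reduction step]
Let $r>0$ and $R=2^{2+1/\eta}r$. Let $\rho$ be a measure of the class, and let $S$ be a set of measures of the class within distance $R$ of $\rho$. A \emph{reduction step with factor $D\geq1$} for $(\rho,r,S)$ is a randomized data structure with the following guarantee. If the query $q$ is within $R$ of $\rho$ and within $r/D$ of some element of $S$, then with probability at least $1/3$ it returns an element of $S$ within $r/4$ of $q$.
\end{definition}

\begin{proposition}\label{prop:ladder}
Suppose that for all $\rho$, $S$ and $r\in\{2^{-\beta},2^{1-\beta},\dots,2^\beta\}$, a reduction step with factor $D$ can be built in polynomial time, with size $|S|^{1+3\eta}\poly(P,\beta,\log|S|)$ and with time $|S|^{2\eta}\poly(P,\beta,\log|S|)$ on every query. Then any $n$ measures of the class have a $D$-approximate nearest neighbor structure, built in polynomial time, with size $n^{1+4\eta}\poly(P,\beta,\log n)$ and query time $n^{2\eta}\poly(P,\beta,\log n)$.
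\end{proposition}

\begin{proof}
Give the data the shortest path metric $\widetilde W$ with edge lengths $\widehat W$, so that $W_p\leq\widetilde W\leq2W_p$. Let $\mathcal B(z,a)$ be the closed balls of the data set in this metric.

For each scale $r$ we construct a sparse cover. Put $k=1/\eta$, $R_0=0$ and $R_{i+1}=2R_i+4r$, so that $R_k<R$. Each data point $z$ has a least index $i<k$ such that $|\mathcal B(z,R_{i+1})|\leq n^\eta|\mathcal B(z,R_i)|$. For each $i$, choose among the points of index $i$ a maximal family of \emph{centers} at mutual distances greater than $2R_i$. The \emph{cluster} of such a center $z$ is $\mathcal B(z,R_{i+1})$. For fixed $i$ the balls $\mathcal B(z,R_i)$ are disjoint, so all the clusters together have size at most $kn^{1+\eta}$. Assign each data point $\nu$ of index $i$ to a center of index $i$ within $2R_i$ of it. The corresponding cluster contains $\mathcal B(\nu,4r)$.

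For each scale and each cluster, build $O(\log(2\beta))$ independent reduction steps, with the center as $\rho$. The stated size follows.

To answer a query $q$, start from any data point $\nu$ and go through the scales in decreasing order. At scale $r$, submit $q$ to the steps of the cluster assigned to $\nu$. Among $\nu$ and the answers, keep a point with the least value of $\widehat W(q,\cdot)$.

Let $\nu^*$ be a nearest neighbor of $q$. At the first scale, $\widehat W(q,\nu)\leq r$. Suppose that this holds at some scale $r$, and that $W_p(q,\nu^*)\leq r/D$. Then $\widetilde W(\nu,\nu^*)\leq4r$, so $\nu^*$ lies in the cluster, and $q$ is within $2R_i+r\leq R$ of its center. The randomness at this scale is independent of $\nu$. Thus, except with probability $1/(6\beta+3)$, one of the steps succeeds and the new point satisfies $\widehat W(q,\nu)\leq r/2$.

With probability at least $2/3$, no such failure occurs at any of the $2\beta+1$ scales. Then either we reach a scale with $\widehat W(q,\nu)\leq r<DW_p(q,\nu^*)$, or we finish with $W_p(q,\nu)<2^{-\beta}$, which means that $W_p(q,\nu)=0$. Since $\widehat W(q,\nu)$ never increases, the final answer is $D$-approximate.
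\end{proof}

\subsection{Finite ground spaces}

When $X$ is finite, the results above apply without further preparation.

\begin{theorem}\label{thm:finite}
Let $X$ be a metric space with $N\geq4$ points and integer distances at most $2^b$. Consider probability measures on $X$ whose weights are multiples of $2^{-b}$. For every fixed $p\geq1$ and $\eta>0$, any $n$ such measures have an $O(\log\log N)$-approximate nearest neighbor structure for $W_p$, built in polynomial time, with size $n^{1+\eta}\poly(N,b)$ and query time $n^\eta\poly(N,b)$.
\end{theorem}

\begin{proof}
We may take $\beta=b+1$. Given $(\rho,r,S)$, let the points $x_i$ run over $X$, and use the frame of radius $R$ with $Y_i=X$. It resolves every measure within $R$ of $\rho$. The lifts lie in $\Sigma(M,H)$ with $M=H=N^2+1$. Set
\[
\alpha=\frac{r}{160R},\qquad\delta=\alpha^{\lceil p\rceil},\qquad\varepsilon=\frac{c_0}{12\ell},\qquad D=\frac{160p}{\varepsilon}.
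\]
Here $\alpha$ and $\delta$ depend only on $p$ and $\eta$, so $D=O(\log\log N)$.

Apply Theorem \ref{thm:poly} to the lifts of the elements of $S$, and query it with $K(q)$, returning nothing if $K(q)$ is empty. If $q$ is within $R$ of $\rho$ and within $r/D=\varepsilon\alpha R/p$ of $\nu^*\in S$, then Proposition \ref{prop:lift}(ii) gives $\haus(K(q),K(\nu^*))\leq c_0/\ell$. So with probability at least $1/2$ some $\nu$ is returned, and Proposition \ref{prop:lift}(iii) gives $W_p(q,\nu)\leq40\alpha R=r/4$. This is a reduction step. We conclude by Proposition \ref{prop:ladder}, after replacing $\eta$ by the reciprocal of an integer larger than $5/\eta$.
\end{proof}

\subsection{Point clouds in arbitrary dimension}

An \emph{$m$-point cloud} is a measure $m^{-1}\sum_{i=1}^m\delta_{a_i}$ with $a_i\in\R^d$, repetitions being allowed. We now come to our main result.

\begin{theorem}\label{thm:clouds}
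Consider $m$-point clouds in the Euclidean space $\R^d$, with $m\geq4$ and with integer coordinates of absolute value at most $2^b$. For every fixed $p\geq1$ and $\eta>0$, any $n$ such clouds have an $O(\log\log m)$-approximate nearest neighbor structure for $W_p$, built in polynomial time, with size $n^{1+\eta}\poly(m,d,b)$ and query time $n^\eta\poly(m,d,b)$.
\end{theorem}

\begin{proof}
Repeating all atoms the same number of times does not change a cloud, so we may assume that $m$ exceeds a constant depending on $p$ and $\eta$. By Birkhoff's theorem, an optimal coupling of two clouds is given by a permutation. In particular, nonzero distances are at least $1/m$, and we may take $\beta=O(b+\log(md))$. As in the previous proof, it remains to construct a reduction step for $(\rho,r,S)$, where $\rho=m^{-1}\sum_i\delta_{x_i}$. Set
\[
\alpha=\frac{r}{640R},\qquad\delta=\tfrac12\,\alpha^{\lceil p\rceil}.
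\]

\smallskip\noindent\textbf{Projections.}
Let $k=O(\log m)$ be the least perfect square with $9m^2\exp(-k/24)\leq1/m$, and let $U:\R^d\to\R^k$ be the random map of Proposition \ref{prop:jl}. We say that $U$ is \emph{good} for a pair of clouds $(q,\nu)$ if it changes all distances between atoms of $\rho$, $q$ and $\nu$ by a factor at most $2$. For a fixed pair, this fails with probability at most $1/m$. A good map also changes the $W_p$ distances between these three clouds by a factor at most $2$. We write $U\mu$ for the image of a cloud $\mu$.

\smallskip\noindent\textbf{Frames.}
For $0\leq j\leq\lceil\log m\rceil$, put $a_j=2^{j+1}R$, and let
\[
Y=\bigcup_j\Big\{z\in\frac{\alpha a_j}{\sqrt k}\,\mathbb Z^k:\ |z|\leq2a_j\Big\}.
\]
The unit cubes centered at the integer points of norm at most $2\sqrt k/\alpha$ lie in a ball of radius $3\sqrt k/\alpha$, whose volume is at most $(13/\alpha)^k$. Hence $|Y|\leq\poly(m)$. If $|y|\leq2mR$, take the least $j$ with $|y|\leq a_j$. Then $a_j\leq\max(2R,2|y|)$, and rounding $y$ to the $j$th lattice gives a point $z\in Y$ with
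\begin{equation}\label{eq:net}
|y-z|\leq\alpha a_j/2\leq\alpha(2R+|y|).
\end{equation}
Consider in $\R^k$ the frame of radius $2R$ with baseline $U\rho$ and sets $Y_i=Ux_i+Y$. If $W_p(U\rho,U\mu)\leq2R$, an optimal permutation moves each atom by at most $2m^{1/p}R\leq2mR$. By (\ref{eq:net}), $U\mu$ is then resolved.

The lifts in this frame are sets of probability vectors in dimension $H=1+m|Y|$, so that $\ell=O(\log\log m)$. Set
\[
\varepsilon=\frac{c_0}{13\ell},\qquad D=\frac{640p}{\varepsilon}=O(\log\log m).
\]
We take $m$ large enough that $m\geq16$ and $20/m\leq\varepsilon$.

\smallskip\noindent\textbf{Products.}
Draw $h=\lceil\log(10|S|)\rceil$ independent maps $U_1,\dots,U_h$. Let $K^a(\mu)$ be the lift of $U_a\mu$ in the frame attached to $U_a$. If this lift is empty, replace it by a fixed vertex of the simplex. Define
\[
\mathbf K(\mu)=h^{-1}\big(K^1(\mu)\times\dots\times K^h(\mu)\big).
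\]
Its coordinates are at most $1/h$, so $\mathbf K(\mu)\subset\Sigma(hH,H)$. The parameter $\ell$ is thus unaffected by $h$. We apply Theorem \ref{thm:poly} to the polytopes $\mathbf K(\nu)$, $\nu\in S$, with independent randomness, and we query it with $\mathbf K(q)$. The bounds on size and time are those required in Proposition \ref{prop:ladder}.

\smallskip\noindent\textbf{Correctness.}
Let $q$ be within $R$ of $\rho$ and within $r/D$ of $\nu^*\in S$. By Markov's inequality, with probability at least $9/10$ the proportion of maps which are not good for $(q,\nu^*)$ is at most $10/m$. For each $\nu\in S$, the probability that at least half of the maps are not good for $(q,\nu)$ is at most $2^hm^{-h/2}\leq2^{-h}$. So with probability at least $9/10$ this happens for no $\nu\in S$. Condition on a choice of maps for which both conclusions hold, an event of probability at least $4/5$.

If $U_a$ is good for $(q,\nu^*)$, then $U_aq$ and $U_a\nu^*$ are resolved, and their distance is at most $2r/D=\varepsilon\alpha(2R)/p$. Proposition \ref{prop:lift}(ii) gives $\haus(K^a(q),K^a(\nu^*))\leq12\varepsilon$. For the other maps, this Hausdorff distance is at most $2$. Therefore
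\[
\haus(\mathbf K(q),\mathbf K(\nu^*))\leq12\varepsilon+20/m\leq c_0/\ell .
\]
By Theorem \ref{thm:poly}, with conditional probability at least $1/2$ we obtain $\nu\in S$ such that
\[
\frac1h\sum_{a=1}^h\dist(K^a(q),K^a(\nu))=\dist(\mathbf K(q),\mathbf K(\nu))\leq\delta .
\]
More than half of the maps are good for $(q,\nu)$, so one of these good maps satisfies $\dist(K^a(q),K^a(\nu))\leq2\delta\leq\alpha^p$. For this map both clouds are resolved, and neither lift has been replaced. Proposition \ref{prop:lift}(iii) yields $W_p(U_aq,U_a\nu)\leq80\alpha R=r/8$, and hence $W_p(q,\nu)\leq r/4$. The overall probability of success is at least $2/5$, so we have a reduction step.
\end{proof}

\begin{remark}
On $\{0,1\}^d$, the Hamming distance is the square of the Euclidean distance. Thus $W_p$ over the Hamming cube is the square of the Euclidean $W_{2p}$. For clouds in the cube, Theorem \ref{thm:clouds} gives the approximation factor $O((\log\log m)^2)$ with the same size and query time.
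\end{remark}

\section*{Conclusion}

For every fixed $p$, nearest neighbors under $W_p$ can be found in sublinear time and nearly linear space, up to a factor which is doubly logarithmic in the number of atoms. The lower bounds known for embeddings and sketches of $W_2$ therefore do not extend to nearest neighbor search. The factor $\log\log m$ has a single origin, namely the number of thresholds in the overflow functional. We do not know whether a constant factor is attainable with comparable resources. Our constants grow exponentially with $p$, so the bottleneck distance $W_\infty$ is not covered, and we have not tried to optimize the degrees of the polynomials in $m$ and $N$.

\appendix
\section{Results on hashing and random projections}

The first result is the locality-sensitive hashing theorem of Indyk and Motwani, in the form in which we use it.

\begin{proposition}\label{prop:lsh}
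Given $n$ rational probability vectors in $\R^M$, each of at most $s$ bits, one can build a randomized structure in time and space $n^{1+\eta}\poly(M,s,\log n)$, with query time $n^\eta\poly(M,s,\log n)$. It returns only data vectors within $\ell_1$ distance $\delta$ of the query. If some data vector is within $\eta\delta/2$ of the query, it returns a vector with probability at least $1/2$.
\end{proposition}

\begin{proof}
For $n$ points of the Hamming cube $\{0,1\}^N$ and a radius $a$, the structure of \cite{HIM} has size and preprocessing time $n^{1+\eta}\poly(N,\log n)$ and query time $n^\eta\poly(N,\log n)$. It returns only points within $a/\eta$ of the query, and it finds one with probability at least $1/2$ whenever there is a point within $a$.

Round all coordinates down to multiples of $\eta\delta/(8M)$ and write them in unary. Up to scaling, this maps the vectors into a Hamming cube of dimension $O(M^2)$ and changes distances by at most $\eta\delta/4$. Use the radius which corresponds to $3\eta\delta/4$. A vector returned is then within $3\delta/4+\eta\delta/4\leq\delta$ of the query.
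\end{proof}

The second result is the version of the Johnson--Lindenstrauss lemma due to Achlioptas \cite{Ach}.

\begin{proposition}\label{prop:jl}
Let $U$ be a $k\times d$ matrix with independent entries, uniform on $\{\pm k^{-1/2}\}$. For every $x\in\R^d$, the inequalities $\frac12|x|^2\leq|Ux|^2\leq\frac32|x|^2$ hold with probability at least $1-2\exp(-k/24)$.
\end{proposition}

\begin{thebibliography}{99}

\bibitem{Ach} D. Achlioptas, Database-friendly random projections: Johnson--Lindenstrauss with binary coins, \emph{J. Comput. System Sci.} 66 (2003), 671--687.

\bibitem{AIK} A. Andoni, P. Indyk and R. Krauthgamer, Earth mover distance over high-dimensional spaces, \emph{Proc. SODA}, 2008.

\bibitem{ANN16} A. Andoni, A. Naor and O. Neiman, Impossibility of sketching of the 3D transportation metric with quadratic cost, \emph{Proc. ICALP}, 2016.

\bibitem{ANN18} A. Andoni, A. Naor and O. Neiman, Snowflake universality of Wasserstein spaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018), 657--700.

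\bibitem{ANNRW} A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn and E. Waingarten, H\"older homeomorphisms and approximate nearest neighbors, \emph{Proc. FOCS}, 2018.

\bibitem{AP} B. Awerbuch and D. Peleg, Sparse partitions, \emph{Proc. FOCS}, 1990.

\bibitem{BG} Y. Bartal and L.-A. Gottlieb, Approximate nearest neighbor search for $\ell_p$-spaces ($2<p<\infty$) via embeddings, \emph{Theoret. Comput. Sci.} 757 (2019), 27--35.

\bibitem{Cha} M. Charikar, Similarity estimation techniques from rounding algorithms, \emph{Proc. STOC}, 2002.

\bibitem{CJLW} X. Chen, R. Jayaram, A. Levi and E. Waingarten, New streaming algorithms for high dimensional EMD and MST, \emph{Proc. STOC}, 2022.

\bibitem{EGH} I. Ekeland, A. Galichon and M. Henry, Comonotonic measures of multivariate risks, \emph{Math. Finance} 22 (2012), 109--132.

\bibitem{HIM} S. Har-Peled, P. Indyk and R. Motwani, Approximate nearest neighbor: towards removing the curse of dimensionality, \emph{Theory Comput.} 8 (2012), 321--350.

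\bibitem{Indyk} P. Indyk, On approximate nearest neighbors under $\ell_\infty$ norm, \emph{J. Comput. System Sci.} 63 (2001), 627--638.

\bibitem{IT} P. Indyk and N. Thaper, Fast image retrieval via embeddings, \emph{Workshop on Statistical and Computational Theories of Vision}, 2003.

\bibitem{JWZ} R. Jayaram, E. Waingarten and T. Zhang, Data-dependent LSH for the Earth Mover's Distance, \emph{Proc. STOC}, 2024.

\bibitem{KP} R. Krauthgamer and N. Petruschka, Fast nearest neighbor search for $\ell_p$ metrics, preprint.

\bibitem{KPS} R. Krauthgamer, N. Petruschka and S. Sapir, The power of recursive embeddings for $\ell_p$ metrics, \emph{Proc. FOCS}, 2025.

\bibitem{MDC} Q. M\'erigot, A. Delalande and F. Chazal, Quantitative stability of optimal transport maps and linearization of the 2-Wasserstein space, \emph{Proc. AISTATS}, 2020.

\bibitem{Villani} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

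\bibitem{Wang} W. Wang, D. Slep\v{c}ev, S. Basu, J. A. Ozolek and G. K. Rohde, A linear optimal transportation framework for quantifying and visualizing variations in sets of images, \emph{Int. J. Comput. Vis.} 101 (2013), 254--269.

\end{thebibliography}
\end{document}
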